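# Finite-Time Blow-up for the Landau Equation with Very Soft Potentials in Large Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the spatially inhomogeneous Landau equation with soft and very soft potentials forms singularities from smooth data when the dimension $d$ is large. Given $\beta_*>2$, the result holds for all large $d$ and all $\beta_*-d\le\gamma\le0$. The initial datum is a local Maxwellian that equals the global Maxwellian outside an arbitrarily small ball and has arbitrarily small relative entropy. The solution stays bounded, but its density becomes infinite in arbitrarily short time. The proof follows a self-similar implosion of the Euler equations. Its main tool is an energy whose velocity weight is Gaussian in the bulk and almost invariant under free transport in the tail.

**Keywords**: Landau equation, very soft potentials, finite-time blow-up, implosion, hydrodynamic limit

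## 1. Introduction

We study the initial value problem

$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,\qquad (x,v)\in\mathbb X\times\mathbb R^d,\tag{1.1}$$

where $\mathbb X=\mathbb R^d$ or $\mathbb T^d$, and $d\ge3$. The Landau operator is

$$Q(G,H)=\operatorname{div}\big(A[G]\nabla H-b[G]H\big)=A[G]:\nabla^2H-e[G]H,$$

with

$$A[G]=a\star G,\quad b[G]=(\operatorname{div}a)\star G,\quad e[G]=(\partial_i\partial_ja_{ij})\star G,\quad a(z)=|z|^\gamma\big(|z|^2\mathrm{Id}-z\otimes z\big).$$

We take $-d<\gamma\le0$. The potential is very soft if $\gamma\le-2$. Let $\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$.

Chen, Nguyen and Yang [CNY] treat very soft potentials in every dimension $d\ge3$. They obtain a global solution when $f_0=F_0-\mu$ is small in a weighted and localized version of the scaling-critical quantity

$$\sup_{x,v}\int|w|^{\gamma+2}|f_0(x,v+w)|\,dw .$$

The main question beyond this theory is whether large smooth data also have global smooth solutions. We show that in large dimension they need not.

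### 1.1 Main results

Write $\mathcal H^N=\{f:\langle v\rangle^Nf\in H^N(\mathbb X\times\mathbb R^d)\}$.

#### 1.1.1 Singular perturbations of a Maxwellian

**Theorem 1.1 (Blow-up for soft and very soft potentials).** *For every $\beta_*>2$ there is $d_0$ with the following property. Let*

$$d\ge d_0,\qquad \beta_*-d\le\gamma\le0,\qquad N\ge10d,\qquad\delta>0 .$$

*There are $r\in(1,2)$, $T\in(0,\delta)$ and a smooth positive local Maxwellian $F_0$ such that:*

1. *$F_0=\mu$ for $|x|\ge\delta$, and*
$$\iint\Big(F_0\log\frac{F_0}\mu-F_0+\mu+\langle v\rangle^2|F_0-\mu|\Big)\,dx\,dv\le\delta .$$

2. *Problem (1.1) has a solution $F\in\mu+C([0,T);\mathcal H^N)$, and $0\le F\le(1+\delta)\|\mu\|_\infty$. It is the only solution in this class, also on shorter time intervals.*

3. *There are smooth profiles $\bar u$ and $\bar c>0$ such that, as $t\uparrow T$,*
$$F\big(t,(T-t)^{\frac1r}\xi,(T-t)^{\frac1r-1}V\big)\to\mu\Big(\frac{V-\bar u(\xi)}{\bar c(\xi)}\Big)$$
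*locally uniformly, and*
$$\int F(t,0,v)\,dv=(1+o(1))\,\bar c(0)^d\,(T-t)^{-d(r-1)/r}.$$

*In particular, (1.1) has no solution in $\mu+C([0,T];\mathcal H^N)$.*

These data have finite norm in the sense of [CNY]. Thus, in this range, the smallness of the critical norm cannot be removed. It also cannot be replaced by smallness of the relative entropy together with a bound on $\|F_0\|_\infty$.

**Remark 1.2 (Range of parameters).** The theorem includes the kernel $\gamma=-3$. Its conclusion is impossible for $\gamma=-d$, because bounded solutions then keep their velocity decay [GHS, Theorem 1.1]. The two conditions in (1.3) below force $d+\gamma>2+2/d$, so the restriction $\beta_*>2$ is asymptotically optimal for the mechanism used here.

We do not compute $d_0$. The three-dimensional problem remains open, and we do not treat the non-cutoff Boltzmann equation.

#### 1.1.2 Imploding backgrounds

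An isentropic monatomic gas with density $c^d$, velocity $u$ and temperature $c^2$ obeys

$$\partial_tc+u\cdot\nabla c+\frac cd\operatorname{div}u=0,\qquad\partial_tu+u\cdot\nabla u+(d+2)c\nabla c=0.\tag{1.2}$$

Its sound speed is $c_*=\sqrt{1+2/d}\,c$. For $t<0$ we write $\tau=-t$ and $\xi=x/\tau^{1/r}$.

**Definition 1.3.** An *admissible implosion* with exponent $r>1$ is a smooth solution of (1.2) on $\{t\le0\}\setminus\{(0,0)\}$, with $c>0$, such that for some $\kappa_0>0$:

- **(A1)** $(u,c)(\varrho^rt,\varrho x)=\varrho^{1-r}(u,c)(t,x)$ for all $\varrho>0$.
- **(A2)** For $|\xi|\le2$, we have $\frac1r+\tau\nabla u\ge\kappa_0+\sqrt{d+2}\,\tau|\nabla c|$ as quadratic forms.
- **(A3)** For $|\xi|\ge1$, we have $\frac{|x|}{r\tau}+u\cdot\frac x{|x|}-c_*\ge\kappa_0\frac{|x|}\tau$.

**Theorem 1.4 (Lifting an implosion).** *Let $d\ge3$ and $-d<\gamma\le0$. Suppose that there is an admissible implosion with*

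$$\varkappa:=(d+\gamma)(r-1)-r>0,\qquad(d+2)(r-1)<d.\tag{1.3}$$

*Then the conclusions of Theorem 1.1 hold for all $N\ge10d$ and $\delta>0$.*

The first condition says that the local Knudsen number tends to zero at the singularity. The second says that the energy is locally finite there.

**Proposition 1.5.** *For each $r_0<2$ and all sufficiently large $d$, there is an admissible implosion with $r>r_0$ and $(d+2)(r-1)<d$.*

Theorem 1.1 follows from these two statements with $r_0=\beta_*/(\beta_*-1)$.

We now sketch the argument. Let $M$ be the local Maxwellian of the implosion. For soft potentials, collisions are too weak at large velocity to absorb the transport derivative of a weight centered on $M$. We therefore use the energy $\iint H^2/\Xi$, where $\Xi$ is the sum of a multiple of $M$ and a multiple of

$$\big(c(t,x)^{2k}+|v|^{2k}\big)^{-1}.$$

The logarithmic transport derivative of this tail decays like a high power of $|v|/c$. The degenerate dissipation absorbs it for every $\gamma>-d$.

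The hydrodynamic part of the perturbation has finitely many growing modes. We add a smoothing damping term to the linear kinetic equation, and cancel that term by a solution of the linearized Euler system with suitable initial data. Away from the origin the gas need not be strongly collisional. There we use the shortness of the time interval, and this is what allows arbitrarily small relative entropy.

**Related works.** Global solutions near a Maxwellian were constructed in [Guo, CM, CNY]. Guillen and Silvestre [GS] excluded blow-up for the homogeneous equation in dimension three.

The closest result to ours is due to Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [BCGJVY], who proved blow-up for $d=3$ and $\sqrt3<\gamma\le2$. The idea of lifting an Euler implosion through finite-codimension stability, and the condition $\varkappa>0$, come from their work. Jiang, Shao, Wei, Zhang and Zhou [JSWZZ] treated the cutoff Boltzmann equation in the same range. They also use a weight with a Gaussian core and a polynomial tail, truncate the background as we do, and differentiate the macroscopic and microscopic parts separately. Their tail estimate uses $\gamma>1$.

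Golding, Henderson and Silvestre [GHS] explain why this mechanism is essentially unavailable for soft potentials in three dimensions. The homoenergetic singularities of [CGN] exist for all potentials, but are not localized perturbations of a Maxwellian.

We also use the Gaussian–polynomial splitting of [Caf], the macro–micro decomposition of [LYY], and derivative-dependent weights as in [Guo]. Smooth Euler implosions were constructed in [MRRS, BCG, SWWZ]. Those theorems do not cover a monatomic gas in large dimension, so we prove Proposition 1.5 here. Its proof uses complex matching in the spirit of [KS].

Section 2 contains the collision estimates. Section 3 proves Theorem 1.4, and Section 4 proves Proposition 1.5.

## 2. Collision geometry and mixed velocity weights

### 2.1 Notation

In this section all functions depend only on $w\in\mathbb R^d$, and $\langle\cdot,\cdot\rangle$ is the $L^2(dw)$ pairing.

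- Let $\chi=\big(1,w_1,\dots,w_d,(|w|^2-d)/\sqrt{2d}\big)$. Moments are written in bold, as in $\mathbf h=\int H\chi$. Put $\mathcal I\mathbf a=\mu\,\mathbf a\cdot\chi$ and $H^\perp=H-\mathcal I\mathbf h$. We call $H$ *microscopic* if $\mathbf h=0$.
- For a test function $\phi$, put $\mathbf p=\int\mu\phi\chi$ and $\phi^\circ=\phi-\mathbf p\cdot\chi$. If $S$ is microscopic, then $\langle S,\phi\rangle=\langle S,\phi^\circ\rangle$.
- Let $\mathbf LH=Q(\mu,H)+Q(H,\mu)$. Then $\mathbf L\mathcal I=0$, and $Q(G,H)+Q(H,G)$ is always microscopic.
- Let $\mathcal G=\sqrt\mu\,\mathcal S(\mathbb R^d)$, where $\mathcal S$ is the Schwartz space.
- For vectors, $|X|_\sigma^2=\langle w\rangle^\gamma(|X|^2+|w\wedge X|^2)$. Recall that $A[\mu]X\cdot X\approx|X|_\sigma^2$.
- Put $|G|_*=\|\langle w\rangle^{2d}G\|_{L^2}$ and $|G|_\infty=\|\langle w\rangle^{2d}G\|_{L^\infty}$.
- For a positive weight $\varpi$, put
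$$|H|_{\varpi,+}^2=\int\frac{|\nabla H|_\sigma^2+\langle w\rangle^{\gamma+2}H^2}{\varpi},\qquad|\phi|_{\varpi,\dagger}^2=\int\big(\varpi|\nabla\phi|_\sigma^2+\mu\langle w\rangle^\gamma\phi^2\big).$$
The norm dual to $|\cdot|_{\varpi,\dagger}$ is denoted by $|\cdot|_{\varpi,-}$.

### 2.2 Estimates for the coefficient functions

**Lemma 2.1.** *We have*

$$|A[G]X\cdot Y|\lesssim|G|_\infty|X|_\sigma|Y|_\sigma,\qquad|e[G]|\lesssim|G|_\infty\langle w\rangle^\gamma.\tag{2.1}$$

*Moreover, uniformly in the weight $\varpi$,*

$$|Q(G,H)|_{\varpi,-}\lesssim|G|_\infty|H|_{\varpi,+},\tag{2.2}$$

$$|Q(G,H)|_{\varpi,-}\lesssim|G|_*\sup_w\langle w\rangle^{2d}\varpi^{-1/2}\big(|H|+|\nabla H|\big).\tag{2.3}$$

*Proof.* Set $G^\sharp(w)=\int|w-w_*|^\gamma\langle w_*\rangle^2|G(w_*)|\,dw_*$. Since $a(z)X\cdot X=|z|^\gamma|z\wedge X|^2$,

$$|A[G]X\cdot Y|\lesssim\langle w\rangle^{-\gamma}G^\sharp|X|_\sigma|Y|_\sigma,\qquad|b[G]|\lesssim\langle w\rangle G^\sharp,\qquad|e[G]|\lesssim G^\sharp .$$

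The divergence form of $Q$ therefore gives

$$|Q(G,H)|_{\varpi,-}^2\lesssim\int\big(\langle w\rangle^{-\gamma}G^\sharp\big)^2\,\frac{|\nabla H|_\sigma^2+\langle w\rangle^{\gamma+2}H^2}{\varpi}.$$

The lemma now follows from

$$G^\sharp\lesssim|G|_\infty\langle w\rangle^\gamma,\qquad\|\langle w\rangle^{-d}G^\sharp\|_{L^2}\lesssim|G|_*.\tag{2.4}$$

The first bound is direct. For the second, split $|z|^\gamma$ into an integrable part and a bounded part. ∎

Integration by parts also gives, for a smooth weight $n$,

$$\langle Q(G,n\phi),\phi\rangle=-\int nA[G]\nabla\phi\cdot\nabla\phi+\frac12\int Q(G,n)\phi^2.\tag{2.5}$$

The next lemma is classical; see [Guo, MS]. We recall a proof that works in any dimension.

**Lemma 2.2.** *We have*

$$-\langle\mathbf L(\mu\phi),\phi\rangle\gtrsim\int\mu\big(|\nabla\phi^\circ|_\sigma^2+\langle w\rangle^{\gamma+2}|\phi^\circ|^2\big).\tag{2.6}$$

*If $P$ is a polynomial and $\mu P$ is microscopic, then $\mathbf LG=\mu P$ has a solution $G\in\mathcal G$.*

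*Proof.* The left side of (2.6) equals

$$\frac12\iint\mu\mu_*\,a(w-w_*)(\nabla\phi-\nabla\phi_*)\cdot(\nabla\phi-\nabla\phi_*).$$

It vanishes only on the span of $\chi$. It differs from $\int\mu A[\mu]\nabla\phi\cdot\nabla\phi$ by a compact form, because $a$ is locally integrable. Integration by parts with $\nabla\mu=-w\mu$ gives, for some $R$,

$$\int\mu\langle w\rangle^{\gamma+2}\phi^2\lesssim\int\mu|\nabla\phi|_\sigma^2+\int_{|w|\le R}\phi^2.\tag{2.7}$$

The usual compactness argument yields (2.6).

The Lax–Milgram theorem now gives a solution $G=\mu\phi$. It satisfies

$$\operatorname{div}(\mu A[\mu]\nabla\phi)=\mu P-Q(G,\mu).$$

By (2.4), the right side divided by $\sqrt\mu$ has all moments in $L^2$. Test with $\phi$ times bounded radial approximations of $\langle w\rangle^{2j}$, and use (2.7). This shows that $\sqrt\mu\phi$ has all moments in $L^2$.

The equation for $\sqrt\mu\phi$ is elliptic, with polynomial bounds on its coefficients and on the inverse of its ellipticity. The term $Q(G,\mu)$ has as many derivatives as $G$. Interior elliptic estimates and induction give $\sqrt\mu\phi\in\mathcal S$. ∎

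### 2.3 Coercivity with a polynomial tail

A *mixed weight* is a function

$$\varpi=\mu+\eta n,\qquad n=\big(1+|w+w_0|^{2k}\big)^{-1},$$

where $k\ge4d$ is an integer, $\eta>0$, and $w_0$ ranges over a bounded set. We write $\varpi\prec\varpi'$ if $\eta\lesssim\eta'$ and $k\ge k'+4d$. In that case $\varpi\lesssim\varpi'$.

Given $H$, put $\phi=H/\varpi$ and

$$|H|_\varpi^2=\int\varpi\phi^2,\qquad\Theta^2=\int\langle w\rangle^\gamma\big(\mu|\phi^\circ|^2+\eta n\phi^2\big),$$

$$D^2=\int\mu\big(|\nabla\phi^\circ|_\sigma^2+\langle w\rangle^{\gamma+2}|\phi^\circ|^2\big)+\eta\int n\big(|\nabla\phi|_\sigma^2+\langle w\rangle^\gamma\phi^2\big).$$

**Lemma 2.3.** *There are $\eta_0,\kappa_1>0$, depending on $k$, such that the following estimates hold uniformly for $0<\eta\le\eta_0$.*

*(a) $\Theta\le\min\{D,|H|_\varpi\}$, $\ |\phi^\circ|_{\varpi,\dagger}\lesssim D$, and*

$$|\mathbf h-\mathbf p|^2+|H^\perp|_*^2+\int\langle w\rangle^\gamma\big(\varpi|\phi^\circ|^2+\varpi^{-1}|H^\perp|^2\big)\lesssim\Theta^2 .$$

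*(b) If $\varpi\prec\varpi'$, then $|H^\perp|_{\varpi',+}\lesssim D$.*

*(c) $\langle\mathbf LH,\phi\rangle\le-\kappa_1D^2+C\eta|\mathbf p|^2$.*

*(d) $|\langle Q(Z,H),\phi^\circ\rangle|\lesssim|Z|_\infty D\,(D+|\mathbf h|)$.*

*Proof.* We have

$$\mathbf h-\mathbf p=\eta\int n\phi\chi,\qquad H^\perp=\mu\phi^\circ+\mu(\mathbf p-\mathbf h)\cdot\chi+\eta n\phi,$$

$$|\eta n\phi|_*\lesssim\eta^{1/2}\Theta,\qquad\eta^{1/2}|\mathbf p|\lesssim\Theta .$$

These give (a). They also give (b), since $\langle w\rangle^2(\eta n)^2/\varpi'\lesssim\eta n$.

For (c), put $y=w+w_0$. Then $\nabla^2n=n_1\mathrm{Id}+n_2\,y\otimes y$, with $n_1=-(2k+o(1))|w|^{-2}n$ as $|w|\to\infty$ and $|n_2|\lesssim\langle w\rangle^{-4}n$. Also $|y|_\sigma^2\lesssim\langle w\rangle^{\gamma+2}$. Hence (2.1) gives

$$|Q(Z,n)|\lesssim|Z|_\infty\langle w\rangle^\gamma n.\tag{2.8}$$

At infinity, $\operatorname{tr}A[\mu]\sim(d-1)|w|^{\gamma+2}$ and $e[\mu]\sim-(d-1)(d+\gamma)|w|^\gamma$. Therefore

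$$Q(\mu,n)=(d-1)\big(d+\gamma-2k+o(1)\big)|w|^\gamma n,$$

and the leading coefficient is negative. Now write

$$\langle\mathbf LH,\phi\rangle=\langle\mathbf L(\mu\phi),\phi\rangle+\eta\langle Q(\mu,n\phi),\phi\rangle+\langle Q(\eta n\phi,\mu),\phi\rangle .$$

By (2.6) and (2.5), the first two terms are at most $-2\kappa_1D^2+C\eta(D^2+|\mathbf p|^2)$. By (2.3) with weight $\mu$, the third is $O(\eta^{1/2}D(D+|\mathbf p|))$. This proves (c).

For (d), split $H=\mu\phi+\eta n\phi$. The first part is bounded by (2.2) and (a). The pairing $\langle Q(Z,\eta n\phi),\phi\rangle$ is bounded by (2.5), (2.1) and (2.8). The remaining pairing with $\mathbf p\cdot\chi$ is bounded by (2.2) with weight $\langle w\rangle^2n$. ∎

## 3. Construction of the singular solution

Fix $\varepsilon>0$. We solve

$$\mathcal TF=\mathcal Q(F,F),\qquad\mathcal T=\partial_t+v\cdot\nabla_x,\qquad\mathcal Q=\varepsilon Q,\tag{3.1}$$

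on $[t_0,0)$, where $t_0=-\tau_0$. The spatial domain is $\mathbb R^d$ or a torus containing the ball of radius $5$. Constants may depend on $\varepsilon$, but not on $\tau_0$. The symbol $o(1)$ refers to $\tau_0\to0$.

### 3.1 The background flow

We first modify the implosion away from the origin. Choose smooth data at $t=0$, with $c>0$, that agree with the implosion for $\frac12\le|x|\le2$ and equal $(0,1)$ for $|x|\ge3$. Solve (1.2) backward for a short time. By finite speed of propagation, this solution agrees with the implosion near $|x|=1$, and we use it for $|x|\ge1$. The resulting solution $(u,c)$ equals $(0,1)$ for $|x|\ge4$.

Choose a smooth length scale $L\approx\min\{1,\tau^{1/r}+|x|\}$. We require that $L=\tau^{1/r}$ for $|\xi|\le4$ and that $L$ is constant for $|x|\ge4$. Put $\Lambda=L^r$ and $\mathfrak l=\log(2+1/L)$. By (A1) and a suitable choice of $L$,

$$c\approx L^{1-r},\qquad c^{-1}|\partial_t^i\partial_x^\alpha(u,c)|+L^{-1}|\partial_t^i\partial_x^\alpha L|\lesssim\Lambda^{-i}L^{-|\alpha|}.\tag{3.2}$$

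Set $w=(v-u)/c$ and $M=\mu(w)$. At fixed $(t,x)$ we regard functions of $v$ as functions of $w$ and apply the notation of Section 2. Derivatives in $t$ and $x$ are always taken at fixed $v$. The components of $\chi(w)$ span the same space as $1,v,|v|^2$. Hence all $(t,x,v)$-derivatives of a microscopic function are microscopic.

If $Q_w$ denotes the Landau operator in the variable $w$, then

$$\mathcal Q=\frac{1}{\mathrm{Kn}\,\Lambda}Q_w,\qquad\mathrm{Kn}:=\frac1{\varepsilon c^{d+\gamma}\Lambda}\approx L^\varkappa .$$

Put $\mathcal LH=\mathcal Q(M,H)+\mathcal Q(H,M)$ and $\mathcal Q^\perp(Z,H)=\mathcal Q(Z,H)^\perp$. The Euler equations say that $\mathcal TM$ is microscopic.

For $\mathbf a(t,x)\in\mathbb R^{d+2}$, decompose

$$\mathcal T\mathcal I\mathbf a=\mathcal I\mathcal E\mathbf a+\mathcal J\mathbf a,\qquad\mathcal E=\partial_t+u\cdot\nabla+cE_i\partial_i+B .$$

Here $E_i=\int w_i\,\chi\otimes\chi\,\mu$ and $B=\int\chi\otimes\mathcal T(M\chi)\,dw=O(\Lambda^{-1})$. The remainder

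$$\mathcal J\mathbf a=c\,(w_i\chi M)^\perp\cdot\partial_i\mathbf a+(\mathcal T(M\chi))^\perp\cdot\mathbf a$$

is microscopic. The matrices $E_i$ are symmetric, and $\|cE_iy_i\|=c_*|y|$.

We also need an escape function. Let $\Psi_0(|\xi|)$ be smooth and nonincreasing, constant for $|\xi|\le1$, with negative derivative for $|\xi|\ge2$, and equal to $|\xi|^{-r}$ for large $|\xi|$. Let $\psi_0(x)$ be a cutoff supported in $|x|<1$ and equal to one for $|x|\le\frac12$. Put $\Psi=\psi_0\Psi_0+\tau$. This function is bounded. By (A3), for small $\tau_0$,

$$(\partial_t+u\cdot\nabla)\Psi+c_*|\nabla\Psi|\le-\kappa_2\Lambda^{-1}\mathbf 1_{|\xi|\ge2}\tag{3.3}$$

with $\kappa_2>0$. Indeed, the terms containing $\nabla\psi_0$ are $O(\tau)$ and are absorbed by $\partial_t\tau=-1$.

For $\nu\in(\varkappa/2,\varkappa)$ and $\Gamma\ge0$, define the spatial weights

$$\Omega=L^{-d-2\nu}e^{\Gamma\Psi},\qquad\Omega_j=L^{2j}\Omega .$$

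### 3.2 Estimates for the linearized Euler system

Sums over derivatives always run over ordered strings of indices. Define

$$\mathcal B_j[\mathbf a]=\sum_{|\alpha|=j}\Big\{\big[(\partial_t+u\cdot\nabla+cE_i\partial_i)\Omega_j\big]\partial^\alpha\mathbf a\cdot\partial^\alpha\mathbf a-2\Omega_j[\partial^\alpha,\mathcal E]\mathbf a\cdot\partial^\alpha\mathbf a\Big\}+\frac{C_0}\Lambda\Omega_j|\nabla^j\mathbf a|^2 .$$

The constant $C_0$ depends only on the background. We take it so large that $\int\mu|\mathcal T\log(c^d\mu)|(\mathbf p\cdot\chi)^2\le C_0|\mathbf p|^2/\Lambda$, and that solutions of $\mathcal E\mathbf a=\mathbf f$ satisfy

$$\frac d{dt}\int\Omega_j|\nabla^j\mathbf a|^2\le\int\big(\mathcal B_j[\mathbf a]+2\Omega_j\nabla^j\mathbf f\cdot\nabla^j\mathbf a\big).\tag{3.4}$$

Write $I_j=\Omega_j|\nabla^j\mathbf a|^2$. We claim that

$$\Lambda\mathcal B_j\le\begin{cases}(C_1-2\kappa_0j)I_j+C(j)\sum_{i<j}I_i,&|\xi|\le2,\\[2pt]-\kappa_2\Gamma I_j+C(j)\sum_{i\le j}I_i,&|\xi|\ge2.\end{cases}\tag{3.5}$$

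The constants are independent of $\Gamma$ and $\nu$, and $C_1$ is independent of $j$.

The second bound follows from (3.2) and (3.3). For the first, the top-order part of $\sum[\partial^\alpha,\mathcal E]\mathbf a\cdot\partial^\alpha\mathbf a$ is

$$j\sum_{|\alpha'|=j-1}\sum_{i,l}(\partial_lu_i+\partial_lc\,E_i)X_i\cdot X_l,\qquad X_i=\partial_i\partial^{\alpha'}\mathbf a .$$

The terms containing $E_i$ are bounded by $\sqrt{d+2}\,|\nabla c||X|^2$. The factor $L^{2j}$ contributes $-2jI_j/(r\tau)$. Now apply (A2) and (3.3).

Fix an integer $m\ge\max\{12d,2N\}$ with $2\kappa_0m-C_1\ge2\varkappa/r+4$.

Let $\psi(\xi)$ be a cutoff supported in $|\xi|<3$ and equal to one for $|\xi|\le2$. Let $J$ be convolution in $\xi$ with a mollifier of width $\iota$ and nonnegative Fourier transform. Define

$$\mathcal K\mathbf a=\Gamma'\tau^{-1}\psi\,J(\psi\mathbf a).$$

**Lemma 3.1.** *Let $\lambda_0\ge\dots\ge\lambda_m>0$. If $\Gamma'$ is large, then $\Gamma$ is large, and then $\iota$ is small, we have*

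$$\sum_{j\le m}\lambda_j\int\big(\mathcal B_j[\mathbf a]-2\Omega_j\nabla^j\mathcal K\mathbf a\cdot\nabla^j\mathbf a\big)\le-\sum_{j\le m}\lambda_j\int\frac{I_j}\Lambda .$$

*Proof.* On the support of $\psi$ we have $\Lambda=\tau$, and $\Omega_j$ is a function of $t$ times a fixed smooth function of $\xi$. Expand $\nabla^j\mathcal K\mathbf a$ by the Leibniz rule.

Whenever fewer than $m$ derivatives fall on $\mathbf a$, we may replace $J$ by the identity. The error is $O(\iota)\sum_{i\le m}\int I_i/\Lambda$. In the one remaining term, we commute $\Omega_m^{1/2}$ with $J$ at the same cost. What is left of that term has the good sign, since $J\ge0$.

Up to these errors, the $\mathcal K$-terms are therefore at most

$$\int\frac{\Gamma'}{\Lambda}\Big(-2\psi^2\sum_{j<m}\lambda_jI_j+C\,\mathbf 1_{|\xi|\ge2}\sum_{j\le m}\lambda_jI_j\Big).$$

Combine this with (3.5). For $|\xi|\le2$, the top order is damped by the choice of $m$, and the lower orders by the choice of $\Gamma'$. For $|\xi|\ge2$, all orders are damped by the choice of $\Gamma$. Finally take $\iota$ small. ∎

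We take $\Gamma$ large enough also to absorb the second line of (3.5) up to order $m+1$.

**Lemma 3.2.** *For all but finitely many $\nu\in(\varkappa/2,\varkappa)$, there is a linear map $\mathbf h\mapsto\mathbf a$ with the following properties. It satisfies $\mathcal E\mathbf a=\mathcal K\mathbf h$ and $\mathbf a(t_0)=\tau_0^{\nu/r}\mathbf a_0(\xi)$, where $\mathbf a_0$ lies in a fixed finite-dimensional subspace of $C_c^\infty(\{|\xi|<3\})$. Moreover,*

$$|\mathbf a_0|^2+\sum_{j\le m+1}\Big(\sup_t\int I_j\,dx+\iint\frac{I_j}\Lambda\,dx\,dt\Big)\lesssim\iint\frac\Omega\Lambda|\mathbf h|^2\,dx\,dt.\tag{3.6}$$

*Proof.* In the variables $s=\log(\tau_0/\tau)$ and $\xi$, the operator $\tau\mathcal E$ is autonomous on $B_2=\{|\xi|<2\}$. By (A3), all characteristics leave through $\partial B_2$. The homogeneous equation therefore defines a semigroup $\mathsf S(s)$ on each $H^j(B_2)$, with no boundary condition. The boundary term in (3.4) has the good sign. So (3.5), with $\Gamma=0$, gives

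$$\|\mathsf S(s)\mathbf a\|_{H^{m+1}}\lesssim e^{-(\varkappa/r+1)s}\|\mathbf a\|_{H^{m+1}}+C(s)\|\mathbf a\|_{H^m}.$$

We use Hennion's theorem [Hen]: if $\|\mathsf S^nx\|\le C\varrho^n\|x\|+C_n|x|$ for all $n$, and the $\|\cdot\|$-unit ball is precompact for $|\cdot|$, then the essential spectral radius of $\mathsf S$ is at most $\varrho$. Hence the spectrum of $\mathsf S(1)$ in $\{|z|\ge e^{-\varkappa/r}\}$ consists of finitely many eigenvalues of finite multiplicity.

Choose $\nu$ so that none of them has modulus $e^{-\nu/r}$. Let $\Pi$ be the finite-rank spectral projection for those of larger modulus. For some $\nu'>0$ and all $s\ge0$,

$$\|\mathsf S(s)(1-\Pi)\|\lesssim e^{-(\nu/r+\nu')s},\qquad\|\mathsf S(-s)\Pi\|\lesssim e^{(\nu/r-\nu')s}.$$

By density, there is a subspace of $C_c^\infty(\{|\xi|<3\})$ that $\Pi$ maps isomorphically onto its range. Choose the initial datum in this subspace so that

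$$\Pi\mathbf a|_{s=0}=-\int_0^\infty\mathsf S(-s)\Pi(\tau\mathcal K\mathbf h)\,ds,$$

and solve $\mathcal E\mathbf a=\mathcal K\mathbf h$ forward on the whole domain.

The operator $\tau\mathcal K$ maps $L^2$ to $H^{m+1}$. Duhamel's formula and Young's inequality therefore bound $|\mathbf a_0|$ and $\|\tau^{-\nu/r}\mathbf a\|_{L^2_sH^{m+1}(B_2)}$ by the square root of the right side of (3.6). The square of the latter norm is comparable to $\sum_{j\le m+1}\iint_{|\xi|\le2}I_j/\Lambda$. Summing (3.4) over $j\le m+1$ and using (3.5) gives the rest. ∎

We fix such a $\nu$.

### 3.3 Estimates for the linear equation

The *order* of $\partial=\partial_x^\alpha\partial_v^\beta$ is $j=|\alpha|+2|\beta|$. We only use orders $j\le m$. Put

$$\mathsf s_\partial=L^{|\alpha|}c^{|\beta|},\qquad\Omega_\partial=\mathsf s_\partial^2\,\Omega .$$

Choose an integer $q\ge4d$ such that $\mathsf s_{\partial'}/\mathsf s_\partial\lesssim c^{q}$ for all $\partial,\partial'$. Given an integer $K$, let $\varpi_\partial=\varpi^K_\partial$ be the mixed weight with

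$$k=K-2qj,\qquad w_0=u/c,\qquad\eta=\eta_*\Omega_\partial\,c^{-d-2k}.$$

This choice gives

$$\Xi_\partial:=\frac{c^d\varpi_\partial}{\Omega_\partial}=\frac{c^dM}{\Omega_\partial}+\frac{\eta_*}{c^{2k}+|v|^{2k}}.\tag{3.7}$$

We use the three families with indices $K$, $K-q$ and $K-2q$. Take $K$ so large that in all of them $k\ge N$ and $\eta\lesssim\mathrm{Kn}^2$. The constant $\eta_*$ will be so small that $\eta\le\eta_0$.

Two of these weights satisfy $\varpi\prec\varpi'$ whenever $k\ge k'+q$. Since $\log(1/\eta)\lesssim\mathfrak l$, we have $\mu\le\eta n$ for $|w|^2\ge C\mathfrak l$. Consequently

$$\langle w\rangle^{8d}\mu\lesssim\mathfrak l^C\varpi,\qquad\langle w\rangle^{8d}\varpi\lesssim\mathfrak l^C\varpi'\quad\text{if }\varpi\prec\varpi'.\tag{3.8}$$

For the same reason, each weight varies by a bounded factor when $x$ moves by a small multiple of $L/\mathfrak l$ and $v$ moves by $c/\mathfrak l$.

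Given $H$, define

$$\mathbf h_\partial=\begin{cases}\partial\mathbf h,&\beta=0,\\0,&\beta\ne0,\end{cases}\qquad H_\partial=\mathcal I\mathbf h_\partial+\partial H^\perp .$$

Let $\phi_\partial,\mathbf p_\partial,\Theta_\partial,D_\partial$ be the quantities of Section 2.3 for $H_\partial$ and $\varpi_\partial$. The energy and the dissipation are

$$\mathsf E=\sum_\partial\lambda_j\int\Omega_\partial|H_\partial|_{\varpi_\partial}^2\,dx,\qquad\mathcal N=\sum_\partial\lambda_j\int\frac{\Omega_\partial}\Lambda\Big(|\mathbf h_\partial|^2+\frac{D_\partial^2}{\mathrm{Kn}}\Big)dx+\frac{\mathsf E}{\tau_0}.$$

Put $\|H\|_K^2=\sup_t\mathsf E+\int\mathcal N\,dt$. We also use

$$\|Z\|_*^2=\sup_t\sum_\partial\int\Omega_\partial|\partial Z|_*^2\,dx,\qquad\mathsf P_K[G]=\sum_\partial\int\frac{\Omega_\partial}\Lambda|\partial G|^2_{\varpi^K_\partial,+}\,dx .$$

The difference $\partial H-H_\partial$ is a combination of elements of $\mathcal G$, with $x$-derivatives of $\mathbf h$ of order less than $j$ as coefficients. Hence Lemma 2.3(b) gives

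$$\|H\|_*\lesssim\|H\|_K,\qquad\mathsf P_{K-q}[H]\lesssim\mathcal N.\tag{3.9}$$

Sobolev embedding at the scales $L$ and $c$ gives

$$\mathsf s_\partial|\partial Z|_\infty\lesssim L^\nu\|Z\|_*\qquad\text{for }j\le m-3d.\tag{3.10}$$

Let $\Theta_\Sigma=\sum\mathsf s_\partial\Theta_\partial$ and $\mathbf h_\Sigma=\sum\mathsf s_\partial|\mathbf h_\partial|$. For every fixed $C$,

$$\int\frac{\Omega}{\Lambda}\,\mathfrak l^C\,\Theta_\Sigma\,(\Theta_\Sigma+\mathbf h_\Sigma)\,dx\le o(1)\,\mathcal N.\tag{3.11}$$

Indeed, by Lemma 2.3(a), $\Omega\Theta_\Sigma^2/\Lambda$ is bounded by $\min\{\mathrm{Kn},\tau_0/\Lambda\}$ times the integrand of $\mathcal N$. Moreover, $\mathfrak l^{2C}\min\{L^\varkappa,\tau_0L^{-r}\}$ tends to zero uniformly in $L$. We call a term *negligible* if it is bounded by $o(1)\mathcal N$.

For a source $S$, define $S_\partial$ in the same way as $H_\partial$. Let $\mathsf Y(t)$ be the best constant, over all $H$, in

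$$\sum_\partial\int\Omega_\partial|\langle S_\partial,\phi_\partial\rangle|\,dx\le\mathsf Y\,\mathcal N^{1/2},$$

and put $\|S\|_{Y_K}=\|\mathsf Y\|_{L^2(dt)}$.

We say that $S$ is *Gaussian of size $f(t,x)$* if each $\mathsf s_\partial\partial S$ equals $f$ times an element of a fixed bounded subset of $\mathcal G$. Then Lemma 2.3(a) and the proof of (3.11) give

$$\|S\|_{Y_K}^2\lesssim\iint\Omega\Lambda f^2\,dx\,dt,\quad\text{with an extra factor }o(1)\text{ if }S\text{ is microscopic.}\tag{3.12}$$

**Lemma 3.3.** *At each time,*

$$\sum_\partial\int\Omega_\partial\,\mathrm{Kn}\,\Lambda\,\big|\partial\mathcal Q^\perp(Z,G)-\mathcal Q(Z,\partial G)\big|^2_{\varpi_\partial,-}\,dx\lesssim\|Z\|_*^2\,\mathsf P_{K-q}[G].\tag{3.13}$$

*Moreover,*

$$\|\mathcal Q^\perp(Z,G)\|_{Y_K}^2\lesssim\|Z\|_*^2\int\mathsf P_K[G]\,dt.\tag{3.14}$$

*Both statements also hold with $K$ replaced by $K-q$.*

*Proof.* The Leibniz rule produces terms $\mathcal Q(\partial_1Z,\partial_2G)$ with $\partial_1\partial_2=\partial$. Suppose that $\partial_1\ne1$. Then $\varpi_{\partial_2}^{K-q}\prec\varpi^K_\partial$.

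If $\partial_1$ has order at most $m-3d$, use (2.2) and (3.10). This gives (3.13) for the term, with the extra factor $L^{2\nu}/\mathrm{Kn}\lesssim1$.

Otherwise $\partial_2$ has order less than $3d$, and $j>9d$. Cover the domain, with bounded overlap, by balls $B$ of radius comparable to $L/\mathfrak l$. Sobolev embedding in $(x,v)$ at the scales $L/\mathfrak l$ and $c/\mathfrak l$, followed by (3.8), gives

$$\sup_{x\in B,\,w}\mathsf s_{\partial_2}^2\frac{\langle w\rangle^{4d}}{\varpi_\partial}\big(|\partial_2G|^2+|\nabla_w\partial_2G|^2\big)\lesssim\frac{\mathfrak l^C}{L^{d}}\sum_{\partial_3}\int_{2B}\mathsf s_{\partial_3}^2|\partial_3G|^2_{\varpi_{\partial_3}^{K-q},+}\,dx,$$

where $\partial_3$ has order at most $7d$. Also

$$\int_B\mathsf s_{\partial_1}^2|\partial_1Z|_*^2\,dx\lesssim L^{d+2\nu}\|Z\|_*^2 .$$

Apply (2.3) and sum over the balls. The extra factor is now $\mathfrak l^CL^{2\nu}/\mathrm{Kn}$. It is bounded because $2\nu>\varkappa$.

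The derivatives of the macroscopic part of $\mathcal Q(Z,G)$ are combinations of elements of $\mathcal G$. Their coefficients are pairings of terms $\mathcal Q(\partial_1Z,\partial_2G)$ with quadratic polynomials. Such polynomials have bounded $\dagger$-norm for every mixed weight. We can therefore repeat the two cases with the weight $\varpi^{K-q}_{\partial_1\partial_2}$, now including $\partial_1=1$. This proves (3.13).

For (3.14), bound $\mathcal Q(Z,\partial G)$ by (2.2) and (3.10). Since $\partial\mathcal Q^\perp$ is microscopic, it pairs only with $\phi_\partial^\circ$, and $|\phi_\partial^\circ|_{\varpi_\partial,\dagger}\lesssim D_\partial$. ∎

We now consider the linear equation

$$\mathcal TH-\mathcal LH+\mathcal I\mathcal K\mathbf h-\mathcal Q^\perp(Z,H)=S.\tag{3.15}$$

Call a function *regular* if it belongs to $C([t_0,0);\mathcal H^n)$ for every $n$. If $\|Z\|_*$ is small, then $A[M+Z]\approx A[M]$ by (2.1) and (3.10). So (3.15) is a linear kinetic Fokker–Planck equation, plus nonlocal terms that are of order zero in $H$ and Gaussian in $v$. For regular $Z$ and $S$, and a datum in every $\mathcal H^n$, it has a regular solution. This is the standard linear theory on compact subintervals of $[t_0,0)$: one adds a vanishing viscosity and uses weighted energy estimates based on (2.5). The next estimate is uniform up to $t=0$.

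**Proposition 3.4.** *The parameters can be chosen so that, if $\tau_0$ and $\|Z\|_*$ are small, regular solutions of (3.15) satisfy*

$$\|H\|_K\lesssim\mathsf E(t_0)^{1/2}+\|S\|_{Y_K}.$$

*The same holds with $K$ replaced by $K-q$.*

*Proof.* *Step 1: the differentiated equations.* Put $\tilde S=S+\mathcal Q^\perp(Z,H)$ and $\mathbf r=\int\chi\,v\cdot\nabla_xH^\perp\,dw$. The macroscopic and microscopic parts of (3.15) are

$$\mathcal E\mathbf h+\mathbf r+\mathcal K\mathbf h=\tilde{\mathbf s},\qquad\mathcal TH^\perp=\mathcal LH^\perp+\mathcal I\mathbf r-\mathcal J\mathbf h+\tilde S^\perp .$$

Therefore

$$\mathcal TH_\partial=\mathcal LH_\partial+[\partial,\mathcal L]H^\perp+\tilde S_\partial+R_\partial,$$

where

$$R_\partial=\begin{cases}-\mathcal I\big(\partial\mathcal K\mathbf h+[\partial,\mathcal E]\mathbf h\big)+[\partial,\mathcal I]\mathbf r-[\partial,\mathcal J]\mathbf h,&\beta=0,\\[2pt][\mathcal T,\partial]H^\perp+\partial(\mathcal I\mathbf r-\mathcal J\mathbf h),&\beta\ne0.\end{cases}$$

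No derivative of order greater than $j$ occurs in $R_\partial$.

By (3.7), $\mathsf E=\sum\lambda_j\iint H_\partial^2/\Xi_\partial\,dv\,dx$. Hence

$$\mathsf E'=\sum_\partial\lambda_j\int\Omega_\partial\Big\{2\langle\mathcal TH_\partial,\phi_\partial\rangle+\int W_\partial\,\phi_\partial^2\,dw\Big\}dx,$$

with

$$W_\partial=\mu\,\mathcal T\log\Omega_\partial-\mu\,\mathcal T\log(c^d\mu)+\eta n\,\frac{\mathcal T(c^{2k})}{c^{2k}+|v|^{2k}} .$$

*Step 2: transport of the weight.* The last term of $W_\partial$ is $O(\Lambda^{-1}\eta n\langle w\rangle^{1-2k})$. Since $1-2k\le\gamma$, it contributes $O(\Theta_\partial^2/\Lambda)$, which is negligible.

The other two terms are $O(\Lambda^{-1}\mu\langle w\rangle^3)$. Insert $\phi_\partial=\mathbf p_\partial\cdot\chi+\phi_\partial^\circ$. By (3.8), Lemma 2.3(a) and (3.11), every term containing $\phi_\partial^\circ$ is negligible. So is the error made in replacing $\mathbf p_\partial$ by $\mathbf h_\partial$. What remains is at most the first and last terms of $\mathcal B_j[\mathbf h]$.

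*Step 3: the terms $R_\partial$.* We have $\langle\mathcal I\mathbf b,\phi_\partial\rangle=\mathbf b\cdot\mathbf h_\partial+O(|\mathbf b|\Theta_\partial)$. Up to negligible errors, the first term of $R_\partial$ for $\beta=0$ thus supplies the commutator in $\mathcal B_j[\mathbf h]$ and the $\mathcal K$-term of Lemma 3.1.

The remaining terms are negligible by (3.11), for the following reasons.

- The terms containing $\mathbf r$ lie in $\mathcal G$, with coefficients $O(\Theta_\Sigma/(\mathsf s_\partial\Lambda))$.
- The terms containing $\mathcal J$ lie in $\mathcal G$ and are microscopic, with coefficients $O(\mathbf h_\Sigma/(\mathsf s_\partial\Lambda))$.
- The commutator $[\mathcal T,\partial]H^\perp$ is a sum of terms $\partial'H^\perp$ of order $j-1$, with $\mathsf s_\partial\approx\Lambda\,\mathsf s_{\partial'}$. By (3.8) and Lemma 2.3(a), $|\langle\partial'H^\perp,\phi_\partial^\circ\rangle|\lesssim\mathfrak l^C\Theta_{\partial'}\Theta_\partial$.

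*Step 4: linear collision terms.* Lemma 2.3(c) gives

$$\langle\mathcal LH_\partial,\phi_\partial\rangle\le-\frac{\kappa_1D_\partial^2}{\mathrm{Kn}\,\Lambda}+\frac{C\eta|\mathbf p_\partial|^2}{\mathrm{Kn}\,\Lambda}.$$

Since $\eta\lesssim\mathrm{Kn}^2$, the last term is bounded by $\min\{\mathrm{Kn},\tau_0/\Lambda\}$ times the integrand of $\mathcal N$. It is therefore negligible.

The commutator $[\partial,\mathcal L]H^\perp$ is a sum of microscopic terms $\mathcal Q(\partial''M,\partial'H^\perp)+\mathcal Q(\partial'H^\perp,\partial''M)$, where $\partial'$ has order $j'<j$. By (2.2), (2.3) and Lemma 2.3(a),(b),

$$\mathsf s_\partial^2\,\big|\langle[\partial,\mathcal L]H^\perp,\phi_\partial\rangle\big|\le\frac{C}{\mathrm{Kn}\,\Lambda}\sum_{j'<j}\mathsf s_{\partial'}D_{\partial'}\,\mathsf s_\partial D_\partial .$$

The constants $C$ and $\kappa_1$ do not depend on $\Gamma$ or $\eta_*$. We first choose the $\lambda_j$ to decrease so fast that half of the dissipation absorbs these terms, for both $K$ and $K-q$. We then fix $\Gamma',\Gamma,\iota$ by Lemma 3.1, and finally $\eta_*$.

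*Step 5: the term containing $Z$.* Pair $\partial\mathcal Q^\perp(Z,H)$ with $\phi_\partial^\circ$. By (3.13) and (3.9), everything except $\mathcal Q(Z,\partial H)$ contributes $O(\|Z\|_*\mathcal N)$.

In that term, write $\partial H=H_\partial+(\partial H-H_\partial)$. Apply Lemma 2.3(d) to the first part and (2.2) to the second. By (3.10), the contribution is at most

$$C\|Z\|_*\int\frac{\Omega L^\nu}{\mathrm{Kn}\,\Lambda}\,\mathsf s_\partial D_\partial\,(\mathsf s_\partial D_\partial+\mathbf h_\Sigma)\,dx\lesssim\|Z\|_*\,\mathcal N,$$

because $L^\nu\lesssim\mathrm{Kn}^{1/2}$.

Combining these steps with Lemma 3.1, we find $\kappa_3>0$ such that

$$\mathsf E'+\kappa_3\mathcal N\le\tau_0^{-1}\mathsf E+C\,\mathsf Y^2 .$$

The time interval has length $\tau_0$, so Grönwall's inequality finishes the proof. ∎

### 3.4 Contraction and preservation of nonnegativity

*Proof of Theorem 1.4.* Write $\mathcal TM=\sum_if_i(t,x)\,\mu P_i(w)$, where the $\mu P_i$ are microscopic and the $P_i$ are polynomials. The coefficients $f_i$ are $O(\Lambda^{-1})$, gain factors on differentiation as in (3.2), and vanish for $|x|\ge4$. By Lemma 2.2, there are $G_i\in\mathcal G$ with $\mathbf LG_i=\mu P_i$.

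For a small $L_0$, let $\vartheta$ be a smooth function of $L/L_0$ that equals one for $L\le L_0$ and vanishes for $L\ge2L_0$. Put

$$F_1=\vartheta\,\mathrm{Kn}\,\Lambda\sum_if_iG_i(w),\qquad S_0=-\mathcal TF_1-(1-\vartheta)\mathcal TM .$$

Then $\mathcal LF_1=\vartheta\,\mathcal TM$. Moreover, $F_1$ and $S_0$ are Gaussian, of respective sizes

$$L^\varkappa\mathbf 1_{L\le2L_0}\qquad\text{and}\qquad\Lambda^{-1}\big(L^\varkappa\mathbf 1_{L\le2L_0}+\mathbf 1_{L\ge L_0,\,|x|\le4}\big).$$

For small $\ell$, the set $\{L\approx\ell\}$ has measure $O(\ell^{d+r})$ in space-time and $O(\ell^d)$ at each time. Hence, by (3.12),

$$\|S_0\|_{Y_K}^2+\mathsf E[F_1](t_0)+\|F_1\|_*^2+\int\mathsf P_K[F_1]\,dt\lesssim L_0^{2(\varkappa-\nu)}+\tau_0L_0^{-C}=:\sigma_0^2 .$$

We make $\sigma_0$ small by choosing first $L_0$ and then $\tau_0$.

Start with $H^0=0$. Given $H^n$, let $\mathbf a^n$ be associated with $\mathbf h^n$ by Lemma 3.2, and put $Z^n=F_1+\mathcal I\mathbf a^n+H^n$. Let $H^{n+1}$ solve (3.15) with $Z=Z^n$ and

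$$S=S_0-\mathcal J\mathbf a^n+\mathcal Q^\perp(Z^n,F_1+\mathcal I\mathbf a^n),$$

$$H^{n+1}(t_0)=\Big[M\big(e^{\mathbf a^n\cdot\chi}-1-\mathbf a^n\cdot\chi\big)-F_1\Big]_{t=t_0}.$$

All iterates are regular.

The term $\mathcal J\mathbf a^n$ is microscopic and Gaussian of size $\Lambda^{-1}\sum_{j\le m+1}L^j|\nabla^j\mathbf a^n|$. The first term in the datum is Gaussian of size $\tau_0^{2\nu/r}|\mathbf a^n_0|^2\mathbf 1_{|\xi|\le3}$. Proposition 3.4, together with (3.6), (3.9), (3.12) and (3.14), gives

$$\|H^{n+1}\|_K\le C\sigma_0+o(1)\|H^n\|_K+C\big(\sigma_0+\|H^n\|_K\big)^2 .$$

By induction, $\|H^n\|_K+\|Z^n\|_*\lesssim\sigma_0$.

The difference $H^{n+1}-H^n$ solves (3.15) with $Z=Z^n$ and source

$$-\mathcal J(\mathbf a^n-\mathbf a^{n-1})+\mathcal Q^\perp\big(Z^n,\mathcal I(\mathbf a^n-\mathbf a^{n-1})\big)+\mathcal Q^\perp\big(Z^n-Z^{n-1},H^n+F_1+\mathcal I\mathbf a^{n-1}\big).$$

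We estimate it with the index $K-q$. By (3.9), $\int\mathsf P_{K-q}[H^n]\,dt\lesssim\sigma_0^2$. Thus

$$\|H^{n+1}-H^n\|_{K-q}\le\big(o(1)+C\sigma_0\big)\|H^n-H^{n-1}\|_{K-q},$$

and the sequence converges.

Let $Z=F_1+\mathcal I\mathbf a+H$ be the limit, and put $F=M+Z$. Since $\mathcal E\mathbf a=\mathcal K\mathbf h$, the damping term cancels. Since $\mathcal Q(Z,Z)$ is microscopic, we obtain

$$\mathcal TF=\mathcal LF_1+\mathcal LH+\mathcal Q(Z,Z)=\mathcal Q(F,F).$$

Also $F\in\mu+C([t_0,0);\mathcal H^N)$. The initial datum $F(t_0)=M\exp(\mathbf a(t_0)\cdot\chi)$ is a smooth positive local Maxwellian, equal to $\mu$ for $|x|\ge4$. By (3.10),

$$|F(t,x,u+cw)-\mu(w)|\lesssim\sigma_0L^\nu\langle w\rangle^{-2d}.\tag{3.16}$$

This gives the upper bound in part 2 and both limits in part 3.

By (2.1) and (3.16), $A[F]\ge0$. The negative part $F_-$ is at most $|F-\mu|$, so it is square integrable. Using (2.5) with $n=1$, we get

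$$\frac d{dt}\|F_-\|_{L^2}^2\le\varepsilon\|e[F]\|_{\infty}\|F_-\|_{L^2}^2 .$$

Hence $F\ge0$.

Let $F'$ be another solution in the same class, with the same datum. Then $G=F'-F$ satisfies $\mathcal TG=\mathcal Q(F,G)+\mathcal Q(G,F')$. Estimate the first term by (2.5) with $n=\langle v\rangle^{-4d}$. Estimate the second by the nondivergence form of $Q$ and (2.4), both applied in $v$. Since $N\ge10d$, on compact time intervals we obtain

$$\frac d{dt}\|\langle v\rangle^{2d}G\|_{L^2}^2\le C\|\langle v\rangle^{2d}G\|_{L^2}^2 .$$

Hence $G=0$.

Finally, $F(t_0+t/\varepsilon,x/\varepsilon,v)$ solves (1.1) and blows up at $T=\varepsilon\tau_0$. Its datum equals $\mu$ for $|x|\ge4\varepsilon$. The integral in part 1 is at most

$$C\varepsilon^d\int_{|x|\le4}c(t_0,x)^{d+2}\,dx\le C'\varepsilon^d\int_{|x|\le4}|x|^{-(d+2)(r-1)}\,dx,$$

where $C'$ depends only on the background. The last integral is finite by (1.3). It remains to choose $\varepsilon$ small in terms of $\delta$. ∎

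## 4. Self-similar profiles in large dimension

### 4.1 Reduction to a scalar equation

Let $1<r<2$. We look for solutions of (1.2) of the form

$$u=-\frac x{r\tau}U(|\xi|),\qquad c=\frac{|x|}{r\tau\sqrt{d+2}}\,\Sigma(|\xi|).$$

With $\mathfrak d=|\xi|\partial_{|\xi|}$, the equations become

$$(1-U)\mathfrak dU-\Sigma\,\mathfrak d\Sigma=\Sigma^2-U(r-U),\qquad(1-U)\mathfrak d\Sigma-\frac1d\Sigma\,\mathfrak dU=-(r-2U)\Sigma.\tag{4.1}$$

Introduce

$$\hbar=\frac{(2-r)^2}{r-1},\qquad\Sigma^2=\frac{r-1}z,\qquad U=r-1+(2-r)\frac g{1+g},\qquad p=\frac g{(1+g)^2}.$$

Then $U(r-U)=(r-1)(1+\hbar p)$. Regard $g$ as a function of $z$, and put $\Delta=\frac{2zg'}{d(1+g)}$. Direct substitution shows that (4.1) follows from

$$\mathfrak dz=2z\,\frac{1-g}{1+\Delta},\tag{4.2}$$

$$2\hbar z^2p'+z(1+\hbar p)-g+\Delta\big(z(1+\hbar p)-1\big)=0.\tag{4.3}$$

We seek a solution of (4.3) that is analytic in a disc $|z|<R$ independent of $d$. For large $d$, this disc contains both the origin and the sonic point.

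### 4.2 The limiting equation

For $1/d=0$, equation (4.3) reads

$$2\hbar z^2p'+z(1+\hbar p)=g.\tag{4.4}$$

**Lemma 4.1.** *There are arbitrarily small $\hbar_*>0$ for which (4.4) has a real-analytic solution $g_*$ on $[0,\infty)$ with $g_*>-1$ and $\sup g_*<1$. Moreover, the linearization of (4.4) in $(g,\hbar)$ at this solution has no nonzero real solution $(\dot g,\dot\hbar)$ with $\dot g$ analytic at $0$.*

*Proof.* *Step 1: a conformal change of variable.* On the upper half of the unit disc, define

$$\zeta=-\frac1{2z}-\frac z2+2\log z-4\log(1-z),\qquad\frac{d\zeta}{dz}=\frac{(1+z)^3}{2z^2(1-z)} .$$

Let $\zeta_0=\zeta(-1)=1-4\log2+2\pi i$. The segment $(0,1)$ is mapped onto $\mathbb R$. The semicircle and the segment $(-1,0)$ are each mapped monotonically onto the ray $\zeta_0+(0,\infty)$. By the argument principle, the half-disc is mapped conformally onto the upper half-plane slit along this ray. The upper edge of the slit corresponds to $(-1,0)$. Near $z=-1$ we have $16(\zeta-\zeta_0)\sim(1+z)^4$.

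Substitute $g=z+(1+z)V$. Equation (4.4) becomes

$$\hbar\frac{dV}{d\zeta}=\frac{1-z}{1-g}\Big[(1+V)^3V-\hbar\frac{zg(1+V)}{(1+z)^3}\Big]-\hbar(1+V)\frac{2z^2(1-z)}{(1+z)^4}=:V+\mathcal R.\tag{4.5}$$

Put $\varrho=\min\{1,|\zeta-\zeta_0|\}$. When $V$ is small and $z$ stays away from $1$,

$$|\mathcal R|\lesssim|V|^2+|\hbar|/\varrho,\qquad|\partial_V\mathcal R|\lesssim|V|+|\hbar|/\varrho.\tag{4.6}$$

*Step 2: two solutions.* Let $\hbar$ be small and complex, with $|\arg\hbar|\le\pi/8$. Put $\zeta_*=\operatorname{Re}\zeta_0-20$ and $\zeta_1=\operatorname{Re}\zeta_0+20$. Define

$$\mathcal O_+=\{\operatorname{Im}\zeta\ge0,\ 0\le\arg(\zeta-\zeta_0)\le9\pi/8\},$$

$$\mathcal O_-=\{0\le\operatorname{Im}\zeta\le2\pi,\ \zeta_*\le\operatorname{Re}\zeta\le\zeta_1-\operatorname{Im}\zeta\}.$$

The first set meets the slit along its upper edge, and the second along its lower edge. On both sets, $z$ stays away from $1$.

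For $\zeta\in\mathcal O_+$, let $\mathcal C_\zeta$ be the ray $\zeta+e^{i\pi/4}\mathbb R_+$. For $\zeta\in\mathcal O_-$, let it be the segment from $\zeta_1$ to $\zeta$. Orient both paths toward $\zeta$. They stay in the respective sets. For $\zeta'\in\mathcal C_\zeta$,

$$\varrho(\zeta')\gtrsim\varrho(\zeta),\qquad\operatorname{Re}\frac{\zeta-\zeta'}\hbar\le-\frac{|\zeta-\zeta'|}{3|\hbar|}.$$

Consider the equation

$$V(\zeta)=\frac1\hbar\int_{\mathcal C_\zeta}e^{(\zeta-\zeta')/\hbar}\,\mathcal R\,d\zeta'$$

on the union of the paths that end at points with $|\zeta-\zeta_0|\ge Y|\hbar|$. By (4.6), for a large fixed $Y$ it is a contraction in the norm $\sup\varrho|V|$. We obtain solutions $V_\pm$ of (4.5), holomorphic in $\zeta$ and $\hbar$, with

$$|V_\pm|\lesssim|\hbar|/\varrho\quad\text{on }\mathcal O_\pm\cap\{|\zeta-\zeta_0|\ge Y|\hbar|\},\qquad V_-(\zeta_1)=0.\tag{4.7}$$

By (4.6), the difference of two small solutions grows exponentially as $\zeta$ moves to the right, unless it vanishes. So there is at most one small solution on the upper edge of the slit. For real $\hbar$, it follows that $V_+$ is real there. Also $V_-$ is real on $[\zeta_*,\zeta_1]$.

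*Step 3: the two solutions differ.* Let $W=V_+-V_-$. We claim that $|W(\zeta_0-Y|\hbar|)|$ is bounded below as $\hbar\to0$.

Suppose not, and put $\sigma=(\zeta-\zeta_0)/\hbar$. Along a subsequence, $V_\pm$ converge on two complementary closed half-planes with the disc $|\sigma|<Y$ removed. The limits are $O(1/|\sigma|)$ and solve

$$\frac{dV}{d\sigma}=(1+V)^3V-\frac{1+V}{4\sigma}.$$

They agree on the left boundary ray, by our assumption and uniqueness for ordinary differential equations. They agree on the right boundary ray, because their difference would otherwise grow exponentially. They therefore form one holomorphic function on $|\sigma|>Y$ that vanishes at infinity.

Write $y(s)=-V(-s)=\sum_{j\ge1}y_js^{-j}$. Then

$$y=-\frac{y'}{(1-y)^3}+\frac1{4s(1-y)^2}.$$

Comparing coefficients gives $y_1=\frac14$ and, by induction, $y_{j+1}\ge jy_j>0$. The series diverges, which is a contradiction.

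*Step 4: choice of $\hbar$.* The segment from $\zeta_0-Y|\hbar|$ to $\zeta_*$ lies in both domains. Along it, $\hbar W'=W(1+O(|\hbar|/\varrho))$. With $\lambda=1/\hbar$, Step 3 gives

$$\log|W(\zeta_*)|=\operatorname{Re}\big((\zeta_*-\zeta_0)\lambda\big)+O(\log|\lambda|).$$

Both $\log|W(\zeta_*)|$ and the main term are harmonic in $\lambda$ in the sector. The gradient estimate for harmonic functions and the Cauchy–Riemann equations give

$$\frac d{d\lambda}\arg W(\zeta_*)\to\operatorname{Im}(\zeta_*-\zeta_0)=-2\pi\qquad\text{as }\lambda\to+\infty .$$

There are thus arbitrarily small $\hbar_*>0$ at which

$$W(\zeta_*)<0,\qquad\partial_\hbar\operatorname{Im}V_+(\zeta_*)\ne0.\tag{4.8}$$

*Step 5: properties of the solution.* Let $g_\pm=z+(1+z)V_\pm$. Let $z_*<z_1$ be the points of $(0,1)$ that correspond to $\zeta_*$ and $\zeta_1$. At $\hbar=\hbar_*$, put $g_*=g_+$.

This function is bounded and holomorphic in a small upper half-disc around $0$. It is real on the negative axis by Step 2. It is real at $z_*$ by (4.8), and hence on $(0,z_*]$. By reflection and removal of the singularity, $g_*$ is analytic at $0$.

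We continue $g_*$ to the right, using $p$ as the unknown. The map $g\mapsto p$ is an increasing bijection from $(-1,1)$ onto $(-\infty,\frac14)$. Since $g_*(z_*)<g_-(z_*)$, comparison gives $g_*(z_1)<g_-(z_1)=z_1$. For $z\ge z_1$, equation (4.4) gives $p'<0$ on the line $g=z_1$. So $g_*$ stays below $z_1$. As long as $|g|<1$, equation (4.4) is linear in $p$ up to a bounded term, so $p$ remains finite. The solution is therefore global and has the stated bounds.

Finally, let $(\dot g,\dot\hbar)$ be a solution of the linearized equation as in the statement. By (4.7) and Cauchy's estimate, $\dot g-\dot\hbar\,\partial_\hbar g_+$ is bounded near $0$. It solves the homogeneous linearized equation, whose nonzero solutions grow exponentially in $1/|z|$ as $z\to0^-$. Hence $\dot g=\dot\hbar\,\partial_\hbar g_+$.

If $\dot\hbar\ne0$, then $\partial_\hbar g_+$ is real for small $z>0$. It solves a real linear equation on $(0,z_*]$, so it is real at $z_*$. This contradicts (4.8). Thus $\dot\hbar=0$ and $\dot g=0$. ∎

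### 4.3 Proof of Proposition 1.5

Choose $\hbar_*$ in Lemma 4.1 so small that the corresponding exponent $r_*\in(1,2)$ exceeds $r_0$.

Let $\mathcal A^i$ be the space of real power series with $\sum(1+j)^i|g_j|R^j<\infty$. Take $R$ so small that $g_*\in\mathcal A^1$ and $\|g_*\|_{\mathcal A^0}<\frac1{10}$. The left side of (4.3) is an analytic function of $(g,\hbar,1/d)\in\mathcal A^1\times\mathbb R^2$, near $(g_*,\hbar_*,0)$, with values in $\mathcal A^0$.

The operator $z^2\frac d{dz}:\mathcal A^1\to\mathcal A^0$ has a one-dimensional kernel and a two-dimensional cokernel. The map $\dot g\mapsto\dot p$ is an isomorphism of $\mathcal A^1$, and the other terms of the linearization are compact. So the derivative in $(g,\hbar)$ is Fredholm of index zero. By Lemma 4.1 it is injective, hence invertible.

The implicit function theorem gives, for all large $d$, solutions $(g_d,\hbar_d)\to(g_*,\hbar_*)$ of (4.3). The exponents $r_d$ tend to $r_*\in(r_0,2)$. Thus $r_d>r_0$ and $(d+2)(r_d-1)<d$ for large $d$.

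Equation (4.3) gives $g_d(0)=0$. By (4.2), $z$ is an analytic function of $|\xi|^2$ with a simple zero at the origin. So $u$ and $c$ are smooth near $\xi=0$, and $c>0$ there.

The eigenvalues of $\frac1r+\tau\nabla u$ are $\frac1r(1-U)$ and $\frac1r(1-U-\mathfrak dU)$. Uniformly in large $d$, both equal $\frac{2-r}r+O(z)$, and

$$\sqrt{d+2}\,\tau|\nabla c|=\frac1r|\Sigma+\mathfrak d\Sigma|=\frac\Sigma r\Big|1-\frac{\mathfrak dz}{2z}\Big|=O(\sqrt z).$$

Hence the inequality in (A2) holds for $z\le z_2$, where $z_2>0$ is small and independent of $d$. Equation (4.2) determines $|\xi|$ only up to a constant factor. We choose it so that $z=z_2$ at $|\xi|=2$. Then $z\ge z_2/16$ at $|\xi|=1$.

For $|\xi|\ge1$ we use (4.1). It is an analytic system in $(U,\Sigma)$ and the parameters $(r,1/d)$ wherever $(1-U)^2\ne\Sigma^2/d$.

Consider first $1/d=0$. Along the solution $g_*$ we have $U<r/2$, and $z\to\infty$ by (4.2). Equation (4.4) can be written as

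$$\big(z^{1/2}(1+\hbar p)\big)'=\tfrac12z^{-3/2}g .$$

Hence $U(r-U)=O(z^{-1/2})$, and $(U,\Sigma)\to(0,0)$. This point is a sink of (4.1), with linear part $-r\,\mathrm{Id}$.

By continuous dependence, for large $d$ the solution exists for all $|\xi|\ge1$, stays uniformly close to the limiting one, and converges to the sink. In particular, $1-U-\Sigma/\sqrt d$ is bounded below by a positive constant. This is (A3).

The sink has no resonances. By Poincaré's linearization theorem, $U$ and $\Sigma$ are analytic functions of $|\xi|^{-r}=\tau/|x|^r$ that vanish at zero. The second equation in (4.1) gives $\mathfrak d\log\Sigma=-r+O(|\xi|^{-r})$, so $|\xi|^r\Sigma$ has a positive limit. Therefore $(u,c)$ extends smoothly to $t=0$ for $x\ne0$, with $c>0$. Property (A1) holds by construction. ∎
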